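\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title[Failure of Strong Unique Continuation]{Failure of Strong Unique Continuation on Alexandrov Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\begin{abstract}
In every dimension $n\gs4$ we construct an Alexandrov space with nonnegative curvature on which a nonzero harmonic function vanishes to infinite order at a regular point. The same mechanism gives, for $n\gs3$, complete noncompact manifolds with positive sectional curvature and infinitely many $L^2$ eigenvalues.
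\end{abstract}

\maketitle

\section{Introduction}

Two classical facts control the local behavior of a harmonic function on a Riemannian manifold. It cannot be too steep, by the gradient estimate of Yau \cite{y75}. It cannot be too flat, by the strong unique continuation theorem.

\begin{thm}\label{thm1.1}{\rm (Aronszajn \cite{a57})}
Let $u$ be a harmonic function on a connected smooth Riemannian manifold. Suppose that at some point $p$,
$$\sup_{B_p(r)}|u|=O(r^m)\quad\text{as }r\to0,\quad\text{for every }m.$$
Then $u\equiv0$.
\end{thm}

The first fact survives on singular spaces with a lower curvature bound. On an Alexandrov space \cite{bgp92}, harmonic functions are defined by the Dirichlet form of Kuwae--Machigashira--Shioya \cite{kms01}. Petrunin \cite{p03} announced their Lipschitz continuity. Zhang--Zhu \cite{zz12} proved a Bochner type formula and Yau's estimate, and Jiang \cite{j14} extended the estimate to $RCD(K,N)$ spaces. Here we ask whether the second fact survives as well.

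The PDE theory does not decide this. Theorem \ref{thm1.1} holds for Lipschitz metrics \cite{aks62}, and unique continuation fails for H\"older coefficients, by the examples of Pli\'s \cite{pl63} and Miller \cite{m74}; see \cite{je25} for recent work in between. The metric tensor of an Alexandrov space need not be Lipschitz, but it is far more constrained than a general H\"older tensor.

The closest earlier result is due to Deng--Zhao \cite{dz23,dz24}. They proved weak unique continuation on $RCD(K,2)$ spaces, and showed that strong unique continuation fails on some $RCD(K,N)$ spaces with $N\gs4$. Their example is a weighted horn. It is collapsed, the zero is the singular tip, and the sectional curvature tends to $-\infty$ there. So it leaves the Alexandrov case open. Under two-sided Ricci bounds, Honda--Lu \cite{hl26} obtained a unique continuation theorem on noncollapsed limit spaces.

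We show that Theorem \ref{thm1.1} is false on Alexandrov spaces, even on those which have no singular points.

\begin{thm}\label{thm1.2}
Let $n\gs4$ and $\delta>0$. There exist a continuous Riemannian metric $G$ on $\R^n$ with $|G-I|\ls\delta$, and a function $u$, such that:
\begin{itemize}
\item[(a)] $(\R^n,G)$ is an Alexandrov space with nonnegative curvature, and all of its points are regular;
\item[(b)] $u$ is a nonzero harmonic function of polynomial growth on $(\R^n,G)$;
\item[(c)] $\sup_{|x|\ls r}|u(x)|=O(r^m)$ as $r\to0$, for every $m$.
\end{itemize}
The metric $G$ is a uniform limit of smooth metrics with nonnegative curvature operator. If $n=4$, it is smooth away from the origin.
\end{thm}

There is also a consequence for smooth manifolds. On Euclidean space, the vanishing order of a harmonic function is at most its degree of growth. Ni \cite{ni04} and Liu \cite{liu16} proved the same for holomorphic functions on K\"ahler manifolds with nonnegative curvature. For harmonic functions, the frequency method \cite{gl86} bounds the vanishing order by the growth, with constants that involve curvature bounds from both sides \cite{ma13}. Our second result says that the upper bound cannot be removed.

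\begin{thm}\label{thm1.3}
Let $n\gs4$ and $\delta>0$. There exist constants $d,C>0$ and a nonzero continuous function $P$ on $\R^n$, homogeneous of degree $d$, with the following property. For every $k$ there is a smooth metric on $\R^n$, within $\delta$ of $I$ and with nonnegative curvature operator, which has a harmonic function $u$ such that $|u-P|\ls C$ on $\R^n$ and $u$ vanishes to order at least $k$ at the origin.
\end{thm}

Let us explain why one might expect the opposite, and where the expectation fails. On a cone, the degrees of homogeneous harmonic functions are determined by the eigenvalues of the cross-section. In nonnegative curvature, the rescaled distance spheres grow as the radius decreases. If their eigenvalues decreased accordingly, the frequency could not increase towards the center. However, the derivative of a simple eigenvalue in the direction of a symmetric tensor $h$ is
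\begin{equation}\label{eq1.1}
-\int h(\nabla\phi,\nabla\phi)+\frac12\int {\rm tr}\,h\cdot\big(|\nabla\phi|^2-\lambda\phi^2\big).
\end{equation}
This is positive when $h\gs0$ is concentrated near the nodal set of $\phi$ and stretches only the directions tangent to it.

This observation is not enough, because the spheres can grow by only a small factor in total, while the frequency must tend to infinity. We use eigenfunctions on $\Sp^3$ which concentrate near tori. Each is lifted a little by enlarging the metric near its own torus. The harmonic function is then handed over to the next eigenfunction. The tori move, so the total enlargement at each point stays small.

Handing a solution from one mode to another is the idea of Pli\'s \cite{pl63}. Cones with slowly varying cross-section were used under Ricci bounds by Colding--Naber \cite{cn13}; see also \cite{oa26} for a recent counterexample on harmonic functions with nonunique cones at infinity. In those settings the cross-section may oscillate. The new point here is an unbounded gain of frequency along a \emph{monotone} and convergent family.

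Formula \eqref{eq1.1} also bears on unique continuation at infinity. It has been expected that the Laplacian of a complete noncompact manifold with positive sectional curvature has no $L^2$ eigenfunctions (see \cite{sy94}). Escobar \cite{e86} proved this under rotational symmetry, and Escobar--Freire \cite{ef92} under additional assumptions including curvature decay. To our knowledge the following counterexample has not been observed before.

\begin{thm}\label{thm1.4}
For every $n\gs3$ there is a complete real analytic convex hypersurface of $\R^{n+1}$, diffeomorphic to $\R^n$ and with positive sectional curvature, whose Laplacian has infinitely many $L^2$ eigenvalues.
\end{thm}

\begin{rem}
We do not settle strong unique continuation in dimension three. Our construction needs gaps between eigenvalues that tend to zero, which Weyl's law excludes on surfaces. Also, the function in Theorem \ref{thm1.2} does not vanish on an open set, so the theorem says nothing against weak unique continuation.
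\end{rem}

Section 2 collects facts on cones, necks and eigenvalues. In Section 3 we transfer a harmonic function through a neck, and in Section 4 we build the metrics on $\Sp^3$. Theorems \ref{thm1.2} and \ref{thm1.3} are proved in Section 5. Section 6, which can be read independently, proves Theorem \ref{thm1.4}.

\section{Preliminaries}

\subsection{Cones and harmonic functions}
Until the end of Section 5 we work on $\R^4$. We write $r=|x|$ and $B_\rho=\{r<\rho\}$, and we identify $\R^4\setminus\{0\}$ with $(0,\infty)\times\Sp^3$. The round metric on $\Sp^3$ is $g_{\Sp}$. A metric on $\R^4$ is regarded as a matrix function $G(x)$. For $0<\omega\ls1$ and a smooth metric $g$ on $\Sp^3$, set
$$C(\omega,g)=\omega^{-2}dr^2+r^2g.$$
This is the cone over $\omega^2g$, and its matrix is homogeneous of degree zero.

\begin{defn}
A smooth metric on $\R^4\setminus\{0\}$ is \emph{admissible} if it has nonnegative curvature operator, equals such a cone near infinity, and equals such a cone near the origin. The latter is its \emph{inner cone}.
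\end{defn}

An admissible metric $G$ is uniformly equivalent to $I$. Put $A_G=\sqrt{\det G}\,G^{-1}$. A function $u\in W^{1,2}_{loc}(\R^4)$ is \emph{$G$-harmonic} if ${\rm div}(A_G\nabla u)=0$ weakly on $\R^4$. Here and below, gradients and norms on $\R^4$ are Euclidean. We set
$$E(u,\rho)=\rho^{-1}\|\nabla u\|_{L^2(B_\rho)},\qquad\text{so that}\qquad E\big(u(\tau\,\cdot),\rho\big)=E(u,\tau\rho).$$
Local boundedness of weak solutions \cite[Theorem 8.17]{gt01} and the Poincar\'e inequality give, for $G$-harmonic $u$,
\begin{equation}\label{eq2.1}
\mathop{\rm osc}_{B_{\rho/2}}u\ls C\,E(u,\rho).
\end{equation}
The constant depends only on the ellipticity of $G$, and no regularity of $G$ is needed.

Suppose that $G=C(\omega,g)$ on $B_{r_0}$. Let $0=\lambda_0<\lambda_1\ls\cdots$ be the eigenvalues of $g$, with orthonormal eigenfunctions $\phi_i$. Define $\alpha(\omega,\lambda)\gs0$ by
$$\omega^2\alpha(\alpha+2)=\lambda,$$
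and let $\alpha_i=\alpha(\omega,\lambda_i)$. By separation of variables, a $G$-harmonic function has on $B_{r_0}$ the expansion
$$u=\sum_{i\gs0}c_i(u)\,r^{\alpha_i}\phi_i,\qquad c_i(u)=\rho^{-\alpha_i}\int_{\Sp^3}u(\rho,\cdot)\,\phi_i\,dv_g\quad(0<\rho<r_0).$$
For $i\gs1$ the functional $c_i$ annihilates constants. We write $\ord u\gs\beta$ if $c_i(u)=0$ whenever $0<\alpha_i<\beta$. The terms of the expansion are orthogonal for the Dirichlet integral of $G$ on each $B_\rho$. Hence $\ord u\gs\beta$ implies
\begin{equation}\label{eq2.2}
E(u,\rho)\ls C(\rho/r_0)^\beta E(u,r_0),\qquad 0<\rho\ls r_0.
\end{equation}

Let $\dot H^1\subset L^4(\R^4)$ be the completion of $C_c^\infty(\R^4)$ in the norm $\|\nabla v\|_2$. Let $u$ be $G$-harmonic, and let $G'$ be an admissible metric that agrees with $G$ outside a bounded set. By the Lax--Milgram theorem there is a unique $G'$-harmonic function
$$u[G']=u+v,\qquad v\in\dot H^1.$$
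It is determined by
\begin{equation}\label{eq2.3}
\int A_{G'}\nabla v\cdot\nabla\xi=-\int(A_{G'}-A_G)\nabla u\cdot\nabla\xi\qquad\text{for all }\xi\in\dot H^1.
\end{equation}

\subsection{Necks}
\begin{defn}
A \emph{neck} from a cone $C_-$ to a cone $C_+$ is an admissible metric which equals $C_-$ for $r\gs1/2$, has inner cone $C_+$, and has positive curvature operator on some closed ball in $B_1\setminus\{0\}$.
\end{defn}

\begin{lem}\label{lem2.3}
Let $g_-,g_+$ be metrics on $\Sp^3$ and let $0<\omega_-<\omega_+\ls1$. Assume that
\begin{itemize}
\item[(i)] $\omega_-^2g_-<\omega_+^2g_+$;
\item[(ii)] every metric on the segment $[g_-,g_+]$ has sectional curvature $>\omega_+^2$.
\end{itemize}
Then there is a neck from $C(\omega_-,g_-)$ to $C(\omega_+,g_+)$ of the form
\begin{equation}\label{eq2.4}
\omega(r)^{-2}dr^2+r^2g(r),\qquad\omega(r)\in[\omega_-,\omega_+],\quad g(r)\in[g_-,g_+].
\end{equation}
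The same conclusion holds if $g_-=g_+=g_{\Sp}$ and $\omega_+=1$.
\end{lem}

\begin{proof}
Let a dot denote $r\partial_r$, and put $S=\frac12g^{-1}\dot g$. For the metric \eqref{eq2.4}, the spheres have unit normal $\omega\partial_r$ and shape operator $\omega r^{-1}(I+S)$. Split the bivectors into radial and tangential ones. By the Riccati and Gauss equations, $r^2$ times the curvature operator has the diagonal blocks
\begin{equation}\label{eq2.5}
-\omega^2\big[(\dot\omega/\omega+S)(I+S)+\dot S\big]\qquad\text{and}\qquad\mathcal R_g-\omega^2\Lambda^2(I+S),
\end{equation}
where $\mathcal R_g$ is the curvature operator of $g$. By the Codazzi equation, the off-diagonal block is $O(|\nabla^gS|)$. In dimension three every bivector is decomposable, so (ii) says that $\mathcal R_g>\omega_+^2$.

Choose $\omega_-<\omega_-'<\omega_+'<\omega_+$ such that $(\omega_-')^2g_-<(\omega_+')^2g_+$. Join the four pairs
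$$(\omega_-,g_-),\quad(\omega_-',g_-),\quad(\omega_+',g_+),\quad(\omega_+,g_+)$$
by straight segments in the variables $(\omega^2,\omega^2g)$, and round off the two corners by convolution. This gives a smooth path $(\omega_s,g_s)$, $s\in[0,1]$, such that
$$\partial_s\omega_s>0,\qquad\partial_s(\omega_s^2g_s)>0,\qquad g_s\in[g_-,g_+].$$
Moreover $g_s$ is locally constant outside a compact interval $K\subset(0,1)$.

Take a smooth function $\varphi$ with $\varphi=0$ on $(-\infty,0]$, $\varphi=1$ on $[1,\infty)$ and $\varphi'>0$ on $(0,1)$. Set $s=\varphi(-\eta\log 2r)$, where $\eta>0$ is small. Where $s\notin K$ we have $S=0$ and $\dot\omega\ls0$, so the curvature operator is nonnegative. Where $s\in K$, the operator
$$-(\dot\omega/\omega+S)=-\tfrac12\dot s\,(\omega^2g)^{-1}\partial_s(\omega^2g)$$
is at least $c\eta$, with $c>0$ independent of $\eta$. So the first block in \eqref{eq2.5} is at least $c'\eta-O(\eta^2)$, the second is at least $c'-O(\eta)$, and the off-diagonal block is $O(\eta)$. For small $\eta$ the curvature operator is therefore positive there.

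In the last case of the lemma $S=0$, and the blocks are $-\omega\dot\omega$ and $1-\omega^2$. Both are nonnegative, and both are positive where $0<s<1$.
\end{proof}

Two consecutive necks can be joined into one, by inserting a small rescaled copy of the second into the inner cone of the first.

\subsection{Eigenvalues in a symmetry class}
A \emph{symmetry class} $(\Gamma,\chi)$ is a finite group $\Gamma\subset O(4)$ with a nontrivial homomorphism $\chi:\Gamma\to\{\pm1\}$. A function $\phi$ belongs to the class if $\phi\circ\gamma=\chi(\gamma)\phi$ for all $\gamma\in\Gamma$. For a $\Gamma$-invariant metric $g$ on $\Sp^3$, we list the eigenvalues in the class, with multiplicity, as
$$0<\lambda_0^\chi(g)\ls\lambda_1^\chi(g)\ls\cdots.$$

\begin{lem}\label{lem2.4}
Let $N$ be a $\Gamma$-invariant neck from $C(\omega_-,g_-)$ to $C(\omega_+,g_+)$, and let $q\gs0$. There is a nonzero finite sum $P$ of homogeneous harmonic functions on $C(\omega_-,g_-)$, of positive degrees at most $\alpha(\omega_-,\lambda_q^\chi(g_-))$, such that
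$$\ord P[N]\gs\alpha\big(\omega_+,\lambda_q^\chi(g_+)\big).$$
\end{lem}

\begin{proof}
The first $q+1$ eigenfunctions of $g_-$ in the class give a $(q+1)$-dimensional space of functions $P$. By uniqueness, $P[N]$ belongs to the class, so only eigenfunctions of the class occur in its expansion at the origin. The vanishing of the first $q$ coefficients is a system of $q$ linear equations for $P$, which has a nonzero solution.
\end{proof}

We also need the usual first order perturbation formula, with an explicit error.

\begin{lem}\label{lem2.5}
Let $g,g'$ be $\Gamma$-invariant with $|g'-g|_g\ls\eta$. Suppose that $\lambda=\lambda_q^\chi(g)$ has distance at least $\kappa\in(0,\lambda]$ from every $\lambda_p^\chi(g)$ with $p\ne q$, and let $\phi$ be its normalized eigenfunction. If $\eta\lambda/\kappa$ is smaller than an absolute constant, then
$$\lambda_q^\chi(g')=\lambda+\int_{\Sp^3}\big(|d\phi|_{g'}^2-\lambda\phi^2\big)dv_{g'}+O(\eta^2\lambda^2/\kappa).$$
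\end{lem}

\begin{proof}
Let $\mathfrak a,\mathfrak m$ be the Dirichlet form and the $L^2$ form of $g$ on the class, and $\mathfrak a',\mathfrak m'$ those of $g'$. Use the norm $\|v\|^2=(\mathfrak a+\lambda\mathfrak m)(v,v)$. By the min-max principle, $\lambda':=\lambda_q^\chi(g')=\lambda+O(\eta\lambda)$. Hence the form
$$\mathfrak e=(\mathfrak a'-\lambda'\mathfrak m')-(\mathfrak a-\lambda\mathfrak m)$$
has norm $O(\eta)$. On $\phi^\perp$ the form $\mathfrak a-\lambda\mathfrak m$ is diagonal, with entries of modulus at least $\kappa/(3\lambda)$.

Write an eigenfunction for $\lambda'$ as $\phi'=t\phi+v$ with $v\perp\phi$. Then $(\mathfrak a-\lambda\mathfrak m)(v,\cdot)=-\mathfrak e(\phi',\cdot)$, so $\|v\|\ls C\eta\lambda\kappa^{-1}\|\phi'\|$. Thus $t\ne0$, and we may take $t=1$. Testing with $\phi$ gives
$$\mathfrak e(\phi,\phi)=-\mathfrak e(v,\phi)=O(\eta^2\lambda^2/\kappa),$$
since $\|\phi\|^2=2\lambda$. Finally, $\mathfrak e(\phi,\phi)=(\mathfrak a'-\lambda\mathfrak m')(\phi,\phi)-(\lambda'-\lambda)+O(\eta^2\lambda)$.
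\end{proof}

\section{Transferring a harmonic function through a neck}

We first show that finitely many coefficients at the origin can be adjusted from any region of positive curvature.

\begin{lem}\label{lem3.1}
Let $G$ be admissible, with positive curvature operator on a closed ball $D\not\ni0$. Let $u$ be a nonconstant $G$-harmonic function, and let $J\gs1$. Then there is a smooth family of admissible metrics $G^b$, for $b$ near $0$ in $\R^J$, such that $G^0=G$, $G^b=G$ outside $D$, and
$$c_i\big(u[G^b]\big)=c_i(u)+b_i,\qquad1\ls i\ls J.$$
\end{lem}

\begin{proof}
By Theorem \ref{thm1.1}, there is an open ball $D_0\subset D$ on which $\nabla u\ne0$. In dimension four, $G\mapsto A_G$ is a diffeomorphism of the cone of positive matrices. So we may perturb $A_G$ by any small smooth symmetric matrix function $B$ supported in $D_0$. If $B$ is small in $C^2$, the new metric is admissible.

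By \eqref{eq2.3}, the new harmonic function depends smoothly on $B$. Its derivative $w_B\in\dot H^1$ in the direction $B$ satisfies
$$\int A_G\nabla w_B\cdot\nabla\xi=-\int B\nabla u\cdot\nabla\xi\qquad\text{for all }\xi\in\dot H^1.$$
It suffices to show that $B\mapsto(c_i(w_B))_{i=1}^J$ is onto. The inverse function theorem, applied on a suitable $J$-dimensional space of matrix functions, then gives the family.

Suppose that $\sum t_ic_i(w_B)=0$ for all $B$. Fix $\rho$ so small that $G$ is conical on $B_{2\rho}$ and $D\cap B_{2\rho}=\varnothing$. The functional
$$L(w)=\int_{\Sp^3}w(\rho,\cdot)\sum_it_i\rho^{-\alpha_i}\phi_i\,dv_g$$
is bounded on $\dot H^1$. So $L(w)=\int A_G\nabla w\cdot\nabla Z$ for some $Z\in\dot H^1$, and $Z$ is $G$-harmonic off the sphere $\{r=\rho\}$. For every $B$,
$$0=L(w_B)=-\int B\nabla u\cdot\nabla Z.$$
Every smooth vector field supported in $D_0$ has the form $B\nabla u$, so $Z$ is constant on $D_0$. By Theorem \ref{thm1.1}, $Z$ is constant on $\{r>\rho\}$, and the constant is zero because $Z\in L^4$. Then $Z$ is harmonic in $B_\rho$ with zero boundary values. Hence $Z\equiv0$, so $L=0$ and all $t_i$ vanish.
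\end{proof}

For $\gamma>0$ and $v\in\dot H^1$ we put
$$\|v\|_{(\gamma)}=\|\nabla v\|_2+\sup_{0<\rho\ls1}\rho^{-\gamma}E(v,\rho).$$

\begin{prop}\label{prop3.2}
Let $G$, $D$ and $u$ be as in Lemma \ref{lem3.1}. Let $C(\omega_-,g_-)$ be the inner cone of $G$, and assume $\ord u\gs\beta$. Let $N$ be a $\Gamma$-invariant neck from $C(\omega_-,g_-)$ to $C(\omega_+,g_+)$. Suppose that
$$\alpha\big(\omega_-,\lambda_q^\chi(g_-)\big)<\beta,\qquad\text{and put}\qquad\beta'=\alpha\big(\omega_+,\lambda_q^\chi(g_+)\big).$$
Let $0<\gamma<\min\{\beta,\beta'\}$. Then for every small $\tau>0$ there is an admissible metric
$$G_\tau(x)=\begin{cases}(G+h_\tau)(x),&|x|\gs\tau,\\ (N+h_\tau')(x/\tau),&|x|\ls\tau,\end{cases}$$
such that $\ord u[G_\tau]\gs\beta'$. Here $h_\tau$ is supported in $D$, and $h_\tau'$ in a fixed closed ball in $B_1\setminus\{0\}$. As $\tau\to0$, both tend to zero in $C^\infty$, and $\|u[G_\tau]-u\|_{(\gamma)}\to0$.
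\end{prop}

Note that no symmetry is required of $G$ or $u$.

\begin{proof}
The proof has three steps. Let $P=\sum p_ir^{\alpha_i}\phi_i$ be given by Lemma \ref{lem2.4}. Fix $r_0<1$ such that $G$ is conical on $B_{2r_0}$ and $D\cap B_{2r_0}=\varnothing$.

\medskip
\noindent\textit{Step 1. Making $P$ dominant at the scale $\tau$.}

Choose $\sigma\in(\gamma,\beta)$ larger than every degree occurring in $P$. Apply Lemma \ref{lem3.1} to all indices with $0<\alpha_i<\beta$, and take $b_i=\tau^{\sigma-\alpha_i}p_i$. Then $b\to0$ as $\tau\to0$. Put $\widehat G_\tau=G^b=G+h_\tau$ and $\widehat u_\tau=u[\widehat G_\tau]$. We have $\|\nabla(\widehat u_\tau-u)\|_2\to0$. On $B_{r_0}$,
\begin{equation}\label{eq3.1}
\widehat u_\tau=u+\tau^\sigma P(\cdot/\tau)+R_\tau,
\end{equation}
where $\ord R_\tau\gs\beta$ and $E(R_\tau,r_0)\to0$. By \eqref{eq2.2},
\begin{equation}\label{eq3.2}
E(u,\rho)\ls C\rho^\beta,\qquad E(R_\tau,\rho)\ls o(1)\rho^\beta\qquad(\rho\ls r_0).
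\end{equation}
Therefore $P_\tau(x)=\tau^{-\sigma}\widehat u_\tau(\tau x)$ satisfies
\begin{equation}\label{eq3.3}
E(P_\tau-P,1)=O(\tau^{\beta-\sigma})\to0.
\end{equation}

\medskip
\noindent\textit{Step 2. Inserting the neck and removing the low modes.}

Let $c'=(c_1',\dots,c_{J'}')$ be the coefficients on $C(\omega_+,g_+)$ of all modes with degree in $(0,\beta')$. The function $P[N]$ is nonconstant, and $c'(P[N])=0$. By Lemma \ref{lem3.1} there are perturbations $N^a$ of $N$, for $a$ in a small closed ball $\mathcal B\subset\R^{J'}$ centered at $0$, such that
$$c'\big(P[N^a]\big)=a.$$
(If $J'=0$, no perturbation is needed.) Let $H_{\tau,a}(x)$ equal $N^a(x)$ on $B_1$ and $\widehat G_\tau(\tau x)$ outside $B_1$. This metric is admissible for $\tau<r_0$, and it equals $N^a$ on $B_{r_0/\tau}$. Put
$$v_a=P[N^a]-P,\qquad v_{\tau,a}=P_\tau[H_{\tau,a}]-P_\tau.$$
Subtracting the equations \eqref{eq2.3} for these two functions, we get
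$$\|\nabla(v_{\tau,a}-v_a)\|_2\ls C\,E(P_\tau-P,1)+C\|\nabla v_a\|_{L^2(\R^4\setminus B_{r_0/\tau})}.$$
The set $\{v_a:a\in\mathcal B\}$ is compact in $\dot H^1$. So, by \eqref{eq3.3}, the right side tends to zero uniformly in $a$.

Hence the continuous maps $\Phi_\tau(a)=c'(P_\tau+v_{\tau,a})$ converge to the identity uniformly on $\mathcal B$. By Brouwer's theorem, $a\mapsto a-\Phi_\tau(a)$ has a fixed point $a_\tau$ for small $\tau$. Then $\Phi_\tau(a_\tau)=0$ and $a_\tau\to0$. We set $G_\tau(x)=H_{\tau,a_\tau}(x/\tau)$. The function
\begin{equation}\label{eq3.4}
u[G_\tau]=\widehat u_\tau+\tau^\sigma v_{\tau,a_\tau}(\cdot/\tau)=\tau^\sigma(P_\tau+v_{\tau,a_\tau})(\cdot/\tau)
\end{equation}
has order at least $\beta'$.

\medskip
\noindent\textit{Step 3. The weighted estimate.}

By \eqref{eq3.4}, $\|\nabla(u[G_\tau]-\widehat u_\tau)\|_2=O(\tau^{\sigma+1})$. So $\|\nabla(u[G_\tau]-u)\|_2\to0$, which also takes care of the radii $\rho\gs r_0$.

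For $\tau\ls\rho\ls r_0$, \eqref{eq3.1} and \eqref{eq3.2} give
$$E(u[G_\tau]-u,\rho)\ls C\sum_{p_i\ne0}\tau^{\sigma-\alpha_i}\rho^{\alpha_i}+o(1)\rho^\beta+C\tau^\sigma.$$
This is $o(1)\rho^\gamma$, because $\tau^{\sigma-\alpha}\rho^\alpha\ls\tau^{\sigma-\max\{\alpha,\gamma\}}\rho^\gamma$ for $0\ls\alpha<\sigma$.

For $\rho\ls\tau$, we apply \eqref{eq2.2} to $P_\tau+v_{\tau,a_\tau}$ on the inner cone of $N$. This gives
$$E(u[G_\tau],\rho)\ls C\tau^\sigma(\rho/\tau)^{\beta'}\ls C\tau^{\sigma-\gamma}\rho^\gamma.$$
In the same range $E(u,\rho)\ls C\tau^{\beta-\gamma}\rho^\gamma$. The proposition follows.
\end{proof}

\section{Increasing metrics with increasing eigenvalues}

This section contains the main construction.

\begin{prop}\label{prop4.1}
Let $\delta>0$. There exist cones $C(\omega_\nu,g_\nu)$ for $\nu\gs0$, and symmetry classes $(\Gamma_\nu,\chi_\nu)$ and integers $q_\nu\gs0$ for $\nu\gs1$, with the following properties.
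\begin{itemize}
\item[(i)] The pairs $(\omega_{\nu-1},g_{\nu-1})$ and $(\omega_\nu,g_\nu)$ satisfy the assumptions of Lemma \ref{lem2.3}, and both $g_{\nu-1}$ and $g_\nu$ are $\Gamma_\nu$-invariant.
\item[(ii)] The quantity $1-\omega_\nu+\|g_\nu-g_{\Sp}\|_{C^2}$ is at most $\delta$ and tends to $0$.
\item[(iii)] Put $\Lambda_\nu^-=\lambda_{q_\nu}^{\chi_\nu}(g_{\nu-1})$ and $\Lambda_\n^+=\lambda_{q_\nu}^{\chi_\nu}(g_\nu)$. Then
$$\Lambda_{\nu+1}^-<\Lambda_\nu^+\quad\text{for all }\nu\gs1,\qquad\text{and}\qquad\Lambda_\nu^+\to\infty.$$
\item[(iv)] For every large integer $k$ there is an index $\nu=\nu(k)$, with $\nu(k)\to\infty$, such that $g_\nu\ls g_{\Sp}$, every metric in $[g_\nu,g_{\Sp}]$ has sectional curvature $>\omega_\nu^2$, and $\lambda_{q_{\nu+1}}^{\chi_{\nu+1}}(g_{\Sp})=k(k+2)$.
\end{itemize}
\end{prop}

\begin{proof}
The sequence consists of finite stages, one for each large integer $k$. Stage $k$ raises the degree by about one. We fix $k$ and put
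$$\eps=k^{-1/8}.$$
All implied constants are absolute, and $o(\cdot)$ refers to $k\to\infty$, uniformly within the stage. We use the coordinates
$$(\cos y\,e^{i\theta_1},\ \sin y\,e^{i\theta_2})\in\Sp^3\subset\mathbb C^2,\qquad0\ls y\ls\pi/2.$$
For $m\in\Z^2$ we write
$$|m|=|m_1|+|m_2|,\qquad Q(m)=\frac{20}{k}m_1^2+\frac{\eps}{8k}m_2^2.$$

\medskip
\noindent\textit{Step 1. A list of modes with small gaps.}

Let $q_*=\lceil200/\eps\rceil$. Consider all pairs of integers $(a,q)$ with
$$0.4k\ls a\ls0.6k,\qquad0\ls q\ls q_*.$$
Order them by increasing $a$ and, for fixed $a$, by decreasing $q$. Call them $(a_j,q_j)$, $1\ls j\ls M$, and set
$$b_j=k-a_j-2q_j,\qquad l_j=\big(a_j,(-1)^jb_j\big),\qquad e_j=k(k+2)+Q(l_j).$$
We also set $l_0=(a_1,b_1)$.

If $a_{j+1}=a_j$, then $e_{j+1}-e_j=\frac\eps{8k}(4b_j+4)\ls\eps/2$. If $a_{j+1}=a_j+1$, the first term of $Q$ increases by at most $25$. In that case $b_{j+1}=b_j-2q_*-1$, so the second term decreases by at least $\frac\eps{8k}\cdot2q_*\cdot0.7k\gs35$. Thus
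\begin{equation}\label{eq4.1}
e_{j+1}\ls e_j+\eps/2\qquad(1\ls j<M).
\end{equation}
At the two ends of the list,
\begin{equation}\label{eq4.2}
e_1=k(k+2)+3.2k+o(k),\qquad e_M=k(k+2)+7.2k+o(k).
\end{equation}

Let $\Gamma_j$ be the finite group of maps $\theta\mapsto\pm\theta+\vartheta$ with $l_j\cdot\vartheta\in\pi\Z$ and $l_{j-1}\cdot\vartheta\in\pi\Z$. Let $\chi_j=\cos(l_j\cdot\vartheta)$. By Fourier expansion, this symmetry class is spanned by the functions
$$\psi(y)\cos(m\cdot\theta),\qquad m=sl_j+tl_{j-1},\quad s\text{ odd},\quad t\text{ even}.$$
We claim that for such $m$,
\begin{equation}\label{eq4.3}
m=\pm l_j\qquad\text{or}\qquad|m|\gs3k/2.
\end{equation}
Indeed, $l_{j-1}$ differs by $O(k^{1/8})$ from $(a_j,-(-1)^jb_j)$. Put $T=\max\{|s|,|t|\}$. The integers $|s+t|$ and $|s-t|$ are odd, and their sum is $2T$. Hence
$$|m|\gs|s+t|a_j+|s-t|b_j-O(Tk^{1/8})\gs k+0.8(T-1)k-O(Tk^{1/8}).$$
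If $m\ne\pm l_j$ then $T\gs2$, and \eqref{eq4.3} follows.

\medskip
\noindent\textit{Step 2. The metrics.}

For a smooth function $f>0$ on $\Sp^3$ which equals $1$ near $y=0$ and $y=\pi/2$, define
$$g^k[f]=f^2dy^2+\frac{d\theta_1^2}{\cos^{-2}y+20/k}+\frac{d\theta_2^2}{\sin^{-2}y+\eps/(8k)}.$$
The inverse of $g^k[1]$ is $g_{\Sp}^{-1}+\frac{20}k\partial_{\theta_1}^{\otimes2}+\frac\eps{8k}\partial_{\theta_2}^{\otimes2}$. So these metrics are smooth on $\Sp^3$, and
\begin{equation}\label{eq4.4}
g^k[1]\ls g^{k+1}[1]\ls g_{\Sp},\qquad\|g^k[1]-g_{\Sp}\|_{C^2}=O(1/k).
\end{equation}

Fix a smooth function $\zeta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\zeta_0=0$ and
$$\zeta_j(y)=\zeta\big(k^{1/3}(\cos^2y-a_j/k)\big),\qquad j\gs1.$$
For $0\ls j\ls M$, define
$$\bar f_j=1+\frac{2\eps}{k^2}\sum_{i<j}\zeta_i,\qquad f_j=\bar f_j+\frac\eps{k^2}\,\zeta_j\big(1-\cos(2l_j\cdot\theta)\big).$$
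Then $f_0=1$, and for $j\gs1$,
\begin{equation}\label{eq4.5}
f_{j-1}=\bar f_j-\frac\eps{k^2}\,\zeta_{j-1}\big(1+\cos(2l_{j-1}\cdot\theta)\big)\ls\bar f_j\ls f_j.
\end{equation}
All three functions in \eqref{eq4.5} are $\Gamma_j$-invariant.

At each point, at most $O(k^{2/3}/\eps)$ of the functions $\zeta_i$ are nonzero. This is where concentration is used. It gives $\|\bar f_j-1\|_{C^2}=O(k^{-2/3})$, and
\begin{equation}\label{eq4.6}
1\ls\bar f_j\ls f_j\ls1+O(k^{-4/3}),\qquad\|g^k[f_j]-g_{\Sp}\|_{C^2}=O(k^{-1/8}).
\end{equation}

\medskip
\noindent\textit{Step 3. The spectrum of the torus invariant metrics.}

Write the volume form of $g^k[f]$ as $fJ(y)\,dy\,d\theta$, where $d\theta$ is the Haar probability measure on the torus. The squared length of the covector $m\cdot d\theta$ is
\begin{equation}\label{eq4.7}
V_m(y)=|m|^2+Q(m)+\big(|m_1|\tan y-|m_2|\cot y\big)^2.
\end{equation}
If $f=f(y)$, the Laplacian preserves the Fourier index $m$, and its eigenvalues with index $m$ are at least $|m|^2$.

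First let $f=1$. The volume form is $e^{2\varpi}dv_{g_{\Sp}}$, where $\varpi=\varpi(y)$ is $O(1/k)$ in $C^2(\Sp^3)$. Multiplication by $e^\varpi$ conjugates $-\Delta_{g^k[1]}$, on functions of index $m$, to
$$-\Delta_{g_{\Sp}}+Q(m)+e^{-\varpi}\Delta_{g_{\Sp}}e^\varpi.$$
The spherical harmonics of index $m$ have degrees $|m|+2p$ for $p\gs0$, each occurring once. So the eigenvalues of $g^k[1]$ with index $m$ are
\begin{equation}\label{eq4.8}
(|m|+2p)(|m|+2p+2)+Q(m)+O(1/k),\qquad p=0,1,2,\dots
\end{equation}

Now let $f=\bar f_j$ and $m=l_j$. Write $V=V_{l_j}$ and $V_*=|l_j|^2+Q(l_j)$. The Rayleigh quotient of $\psi(y)\cos(l_j\cdot\theta)$ equals
\begin{equation}\label{eq4.9}
V_*+\frac{\int\big(f^{-1}\psi'^2+f(V-V_*)\psi^2\big)J\,dy}{\int f\psi^2J\,dy}.
\end{equation}
Since $V\gs V_*$, replacing $f=1$ by $f=\bar f_j$ changes the fraction by a factor $1+O(k^{-4/3})$. For $p\ls q_j+1$, the number \eqref{eq4.8} exceeds $V_*$ by $O(k^{9/8})$. By the min-max principle, these eigenvalues therefore move by $O(k^{-5/24})=o(\eps)$. Recall that $|l_j|+2q_j=k$. In view of \eqref{eq4.3}, we conclude that
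\begin{equation}\label{eq4.10}
\lambda:=\lambda_{q_j}^{\chi_j}\big(g^k[\bar f_j]\big)=e_j+o(\eps),
\end{equation}
and that $\lambda$ has distance at least $k$ from the other eigenvalues in the class.

Its normalized eigenfunction is $\phi=\sqrt2\,\psi(y)\cos(l_j\cdot\theta)$, with $\int\bar f_j\psi^2J\,dy=1$. By \eqref{eq4.9},
\begin{equation}\label{eq4.11}
\int\big(\psi'^2+(V-V_*)\psi^2+|V-\lambda|\psi^2\big)J\,dy=O(k^{9/8}).
\end{equation}
At a point where $\zeta_j\ne1$, we have
$$|a_j\tan y-b_j\cot y|=\frac{|a_j-(k-2q_j)\cos^2y|}{\sin y\cos y}\gs2(k^{2/3}-2q_*)\gs k^{2/3}.$$
So $V-V_*\gs k^{4/3}$ there, by \eqref{eq4.7}. Since $4/3>9/8$, \eqref{eq4.11} yields
\begin{equation}\label{eq4.12}
\int\zeta_j\psi^2J\,dy=1+o(1).
\end{equation}

\medskip
\noindent\textit{Step 4. Enlarging the metric raises the eigenvalue.}

Let $f$ be $f_{j-1}$ or $f_j$. We apply Lemma \ref{lem2.5} to $g=g^k[\bar f_j]$ and $g'=g^k[f]$, with $\eta=O(k^{-2})$ and $\kappa=k$. The error in that lemma is $O(1/k)$. Write $\Theta=l_j\cdot\theta$. The integral in the lemma vanishes for $g'=g$, so it equals
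$$2\iint\Big[\big(f^{-1}-\bar f_j^{-1}\big)\psi'^2\cos^2\Theta+(f-\bar f_j)\psi^2\big(V\sin^2\Theta-\lambda\cos^2\Theta\big)\Big]J\,dy\,d\theta.$$
Now $V\sin^2\Theta-\lambda\cos^2\Theta=(V-\lambda)\sin^2\Theta-\lambda\cos2\Theta$. Using \eqref{eq4.11}, we obtain
$$\lambda_{q_j}^{\chi_j}\big(g^k[f]\big)=\lambda-2\lambda\iint(f-\bar f_j)\cos(2\Theta)\,\psi^2J\,dy\,d\theta+O(k^{-7/8}).$$
For $f=f_{j-1}$ the double integral is zero, by \eqref{eq4.5} and $l_{j-1}\ne\pm l_j$. For $f=f_j$ it equals $-\frac12\eps k^{-2}\int\zeta_j\psi^2J\,dy$. By \eqref{eq4.10} and \eqref{eq4.12},
\begin{equation}\label{eq4.13}
\lambda_{q_j}^{\chi_j}\big(g^k[f_{j-1}]\big)=e_j+o(\eps),\qquad\lambda_{q_j}^{\chi_j}\big(g^k[f_j]\big)=e_j+\eps+o(\eps).
\end{equation}

\medskip
\noindent\textit{Step 5. Joining the stages.}

Put $\Omega_k=1-k^{-1/10}$. Stage $k$ consists of the pairs
$$(\omega_j,g_j)=\Big(\Omega_k+\frac j{2M}(\Omega_{k+1}-\Omega_k),\ g^k[f_j]\Big),\qquad0\ls j<M,$$
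and
$$(\omega_M,g_M)=\big(\Omega_{k+1},\ g^{k+1}[1]\big),$$
with the data $(\Gamma_j,\chi_j,q_j)$ for $1\ls j\ls M$. The last pair of stage $k$ is the first pair of stage $k+1$. We concatenate the stages $k\gs k_0$, where $k_0$ is large, and renumber them by $\nu$. Property (ii) follows from \eqref{eq4.4} and \eqref{eq4.6}.

We check (i). By \eqref{eq4.6}, the metrics in $[g_{j-1},g_j]$ have sectional curvature at least $1-O(k^{-1/8})$, which exceeds $\Omega_{k+1}^2$. For $j<M$, the inequality $\omega_{j-1}^2g_{j-1}<\omega_j^2g_j$ follows from \eqref{eq4.5}. For $j=M$, it follows from
$$g_{M-1}\ls\big(1+O(k^{-4/3})\big)g_M\qquad\text{and}\qquad\omega_M-\omega_{M-1}\gs c\,k^{-11/10}.$$

We check (iii). For $1\ls j<M$, \eqref{eq4.1} and \eqref{eq4.13} give
$$\Lambda_{j+1}^-\ls e_j+\eps/2+o(\eps)<e_j+\eps+o(\eps)=\Lambda_j^+.$$
At the end of the stage we apply \eqref{eq4.8} to $g^{k+1}[1]$, and use \eqref{eq4.2} and \eqref{eq4.3}. This gives
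$$\Lambda_M^+=k(k+2)+7.2k+o(k).$$
The first number $\Lambda^-$ of the next stage is
$$(k+1)(k+3)+3.2k+o(k)=k(k+2)+5.2k+o(k),$$
which is smaller. All numbers $\Lambda^+$ of stage $k$ are at least $k^2$, so (iii) holds.

Finally, let $\nu(k)$ be the index of the first pair of stage $k$. Then (iv) follows from \eqref{eq4.3}, \eqref{eq4.4} and $|l_1|+2q_1=k$.
\end{proof}

\section{Harmonic functions with a zero of infinite order}

\begin{proof}[Proof of Theorems \ref{thm1.2} and \ref{thm1.3}]
It suffices to treat $n=4$. For $n>4$ we take the product with $\R^{n-4}$ and extend all functions constantly along that factor. We may assume $\delta<1/2$. Apply Proposition \ref{prop4.1} with a small constant $\delta'$ in place of $\delta$. By Lemma \ref{lem2.3} there are $\Gamma_\nu$-invariant necks $N_\nu$ from $C(\omega_{\nu-1},g_{\nu-1})$ to $C(\omega_\nu,g_\nu)$. If $\delta'$ is small enough, \eqref{eq2.4} gives
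\begin{equation}\label{eq5.1}
\sup|N_\nu-I|\ls\delta/4,\qquad\sup|N_\nu-I|\to0.
\end{equation}

\medskip
\noindent\textit{Step 1. The induction.}

Choose an eigenvalue $\Lambda_0^+>\Lambda_1^-$ of $g_0$, with eigenfunction $\phi$. For $\nu\gs0$ put $\beta_\nu=\alpha(\omega_\nu,\Lambda_\nu^+)$. Then $\beta_\nu\to\infty$.

Take $\omega_*$ slightly smaller than $\omega_0$. Let $G_0$ be a neck from $C(\omega_*,g_0)$ to $C(\omega_0,g_0)$ given by Lemma \ref{lem2.3}, with $|G_0-I|\ls\delta/4$. Let $D\subset B_1\setminus\{0\}$ be a closed ball on which its curvature operator is positive. Set
$$d=\alpha(\omega_*,\Lambda_0^+),\qquad P=r^d\phi,\qquad u_0=P[G_0].$$
Since $G_0$ is a warped product, $u_0$ is a function of $r$ times $\phi$. So $\ord u_0\gs\beta_0$.

Suppose that $G_{\nu-1}$ is admissible, equals $G_0$ outside $B_1$, has positive curvature operator on $D$, and has inner cone $C(\omega_{\nu-1},g_{\nu-1})$. Suppose also that $u_{\nu-1}=P[G_{\nu-1}]$ has order at least $\beta_{\nu-1}$. This function is nonconstant, because $\nabla P\notin L^2(\R^4)$. Since $\Lambda_\nu^-<\Lambda_{\nu-1}^+$, Proposition \ref{prop3.2} applies with the neck $N_\nu$ and with
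$$\gamma_\nu=\tfrac12\min\{\beta_{\nu-1},\beta_\nu\}.$$
It produces a metric $G_\nu$ and a function $u_\nu=P[G_\nu]$ of order at least $\beta_\nu$. We choose the scale $\tau_\nu\ls2^{-\nu}$ so small that the curvature operator stays positive on $D$ and
\begin{equation}\label{eq5.2}
\|h_{\tau_\nu}\|_{C^\nu}+\|h_{\tau_\nu}'\|_{C^0}\ls2^{-\nu-2}\delta,\qquad\|u_\nu-u_{\nu-1}\|_{(\gamma_\nu)}\ls2^{-\nu}.
\end{equation}

\medskip
\noindent\textit{Step 2. The limit.}

By \eqref{eq5.1} and \eqref{eq5.2}, the metrics $G_\nu$ converge to a metric $G$ with $|G-I|\ls\delta/2$. The convergence is uniform on $\R^4\setminus\{0\}$ and smooth on its compact subsets. Moreover $G(x)\to I$ as $x\to0$, so $G$ extends continuously to the origin.

The functions $u_\nu-P$ converge in $\dot H^1$. So $u_\nu$ converges in $W^{1,2}_{loc}$ to a $G$-harmonic function $u\in P+\dot H^1$, which is nonconstant.

Given $m$, choose $\nu$ such that $\beta_\nu\gs m$ and $\gamma_\mu\gs m$ for all $\mu>\nu$. By \eqref{eq2.2} and \eqref{eq5.2},
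$$E(u,\rho)\ls E(u_\nu,\rho)+\sum_{\mu>\nu}2^{-\mu}\rho^m\ls C_m\rho^m\qquad(\rho\ls1).$$
By \eqref{eq2.1}, $u-u(0)$ vanishes to infinite order at the origin.

The function $u-P$ lies in $L^4$ and is $G$-harmonic outside $B_1$. Apply local boundedness to $u-P$ outside $B_2$, and to $u$ in $B_3$. This gives
\begin{equation}\label{eq5.3}
\sup_{\R^4}|u-P|\ls C,
\end{equation}
where $C$ depends only on $P$ and on a bound for $\|\nabla(u-P)\|_2$. So $u-u(0)$ satisfies (b) and (c) of Theorem \ref{thm1.2}, with harmonicity understood as the weak equation for $G$.

\medskip
\noindent\textit{Step 3. Smooth approximations and the Alexandrov property.}

Let $k$ be large, and let $\nu=\nu(k)$ be as in Proposition \ref{prop4.1}(iv). Take $\omega'$ slightly larger than $\omega_\nu$. Lemma \ref{lem2.3} gives a neck from $C(\omega_\nu,g_\nu)$ to $C(\omega',g_{\Sp})$, and another from $C(\omega',g_{\Sp})$ to the Euclidean cone $C(1,g_{\Sp})$. Together they form a $\Gamma_{\nu+1}$-invariant neck, which tends to $I$ uniformly as $k\to\infty$.

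Apply Proposition \ref{prop3.2} to $(G_\nu,u_\nu)$ with this neck and the data $(\chi_{\nu+1},q_{\nu+1})$. Here $\beta'=\alpha(1,k(k+2))=k$. We obtain a metric $\widetilde G_k$ with nonnegative curvature operator. It is Euclidean near the origin, hence smooth on $\R^4$. The function $\widetilde u_k=P[\widetilde G_k]$ has order at least $k$. Choosing $\tau$ small, we can arrange that
$$|\widetilde G_k-I|\ls\delta,\qquad\sup|\widetilde G_k-G|\to0,\qquad\|\nabla(\widetilde u_k-u_\nu)\|_2\ls1.$$
Then \eqref{eq5.3} holds for $\widetilde u_k$, with a constant independent of $k$. So the functions $\widetilde u_k-\widetilde u_k(0)$ prove Theorem \ref{thm1.3}.

The metrics $\widetilde G_k$ are complete, and their distance functions converge locally uniformly to that of $G$. Toponogov's comparison passes to the limit, so $(\R^4,G)$ is an Alexandrov space with nonnegative curvature. Since $G$ is continuous, every tangent cone is Euclidean, and the Hausdorff measure and the Dirichlet form of this space are the Riemannian ones. Thus $u$ is harmonic in the sense of \cite{kms01,zz12}. This completes the proof of Theorem \ref{thm1.2}.
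\end{proof}

\section{$L^2$ eigenfunctions on convex hypersurfaces}

We now use \eqref{eq1.1} on a cylindrical end. The cross-sections grow towards infinity, and one of their eigenvalues grows with them. This creates an attractive potential. A reflection then separates the bound states from the continuous spectrum, as in the trapped modes of Evans--Levitin--Vassiliev \cite{elv94}.

\begin{proof}[Proof of Theorem \ref{thm1.4}]
\textit{Step 1. The cross-section.}

For $p=(p_1,p')\in\R\times\R^{n-1}$, let $\varrho(p)=1-p_1^2/4-|p'|^2$. Let $Y=\{\varrho=0\}$ be the corresponding ellipsoid. Denote by $g$ its metric, by ${\bf n}$ its outer unit normal, by ${\rm II}>0$ its second fundamental form, and put $H={\rm tr}\,{\rm II}$. Along the equator $\{p_1=0\}$, the principal curvature in the direction of $p_1$ is $1/4$, and the other $n-2$ are equal to $1$.

Let $\mu>0$ be the least eigenvalue of $Y$ on functions odd in $p_1$, with normalized eigenfunction $\phi$. This is the first Dirichlet eigenfunction of a half of $Y$. By Hopf's lemma, $\nabla\phi\ne0$ on the equator. Put
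$$W=2\,{\rm II}(\nabla\phi,\nabla\phi)-H\big(|\nabla\phi|^2-\mu\phi^2\big).$$
On the equator, $W=\big(\frac14-(n-2)\big)|\nabla\phi|^2<0$. So we can fix $L$ so large that $\psi=e^{-Lp_1^2}/|\nabla\varrho|$ satisfies
\begin{equation}\label{eq6.1}
\int_Y\psi W\,dv_g=-\kappa<0.
\end{equation}

\medskip
\noindent\textit{Step 2. The hypersurface.}

Put $\sigma=e^{Lp_1^2}\varrho$. On $\{\varrho>0\}$ we have
$$D^2(1/\sigma)=\sigma^{-3}\big(2\,d\sigma\otimes d\sigma-\sigma D^2\sigma\big).$$
Along $Y$, the form $-D^2\sigma$ is positive definite on $\ker d\sigma$. Hence $D^2(1/\sigma)>0$ near $Y$. So for large $A$ the function
$$F(p)=\frac{e^{-Lp_1^2}}{1-p_1^2/4-|p'|^2}+A|p|^2$$
has positive definite Hessian on all of $\{\varrho>0\}$, and it tends to $+\infty$ at $Y$. Its graph $X=\{t=F(p)\}$ is a complete real analytic convex hypersurface. By the Gauss equation, it has positive sectional curvature. It is invariant under the reflection $p_1\mapsto-p_1$.

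The function $1/F=\sigma/(1+A|p|^2\sigma)$ is smooth near $Y$. By the implicit function theorem, the end of $X$ is parametrized by
$$(t,z)\mapsto\big(t,\ z-s(t,z)\,{\bf n}(z)\big),\qquad z\in Y,\quad t\gg1.$$
Here $s$ is a smooth function of $(1/t,z)$, and $s=\psi/t+O(t^{-2})$. The induced metric is therefore
\begin{equation}\label{eq6.2}
dt^2+g-\frac{2\psi}t\,{\rm II}+O(t^{-2}).
\end{equation}

\medskip
\noindent\textit{Step 3. The odd spectrum.}

The Laplacian of $X$ preserves the subspace of odd functions in $L^2(X)$. By \eqref{eq6.2} and the definition of $\mu$, every odd $v\in C_c^\infty(\{t>T\})$ satisfies
$$\int_X|\nabla v|^2\gs\big(\mu-O(1/T)\big)\int_Xv^2.$$
The essential spectrum depends only on the complement of a compact set. So on odd functions it is contained in $[\mu,\infty)$.

Fix $0\ne\xi\in C_c^\infty((1,2))$, and let $v_R=\xi(t/R)\phi(z)$. This function is odd. By \eqref{eq6.1} and \eqref{eq6.2},
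$$\int_X\big(|\nabla v_R|^2-\mu v_R^2\big)=-\kappa\int_1^2\xi(t)^2\,\frac{dt}t+O(1/R),$$
which is negative for large $R$. The functions $v_R$ with $R=2^j$ have disjoint supports. By the min-max principle, the Laplacian has infinitely many eigenvalues below $\mu$, with odd $L^2$ eigenfunctions.
\end{proof}

\end{document}
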